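\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\def\IR{\mathbf R}
\def\IZ{\mathbf Z}
\def\IN{\mathbf N}
\def\IQ{\mathbf Q}
\def\Mad{\text{\bf Mad}}
\def\Vol{\operatorname{Vol}}
\def\SL{\operatorname{SL}}
\def\lp{\log^{+}}

\begin{document}
\title{Multiplicatively badly approximable points on curves and manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11J13; 11J83 Secondary 11H46; 37A17}
\keywords{Littlewood's conjecture, Davenport's problem, Hausdorff dimension, flows, reciprocals of fractional parts}

\begin{abstract}
On every smooth planar curve with non-zero curvature, the points $(\alpha,\beta)$ with $\liminf q\log q\,\|q\alpha\|\,\|q\beta\|>0$ form a set of full Hausdorff dimension. This fails for every smaller order of growth in place of $\log q$. The result is a sharp multiplicative counterpart of Davenport's problem. It implies the full dimension conjecture of Badziahin and Velani, and it answers a question of L\^e and Vaaler even with $\beta=\alpha^2$. On non-degenerate submanifolds of $\IR^d$ we obtain full dimension with the factor $(\log q)^{d-1}\log\log q$.
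\end{abstract}

\maketitle

\section{Introduction}
Write $\|\cdot\|$ for the distance to $\IZ$, and $\lp q=\max\{1,\log q\}$. For $m\in\IZ^d$ put $\Pi(m)=\prod_i\max\{1,|m_i|\}$. Given $d\geq2$ and $f:\IN\to(0,\infty)$, we consider the sets
\begin{align*}
\Mad(f)&=\Bigl\{\alpha\in\IR^d;\ \liminf_{q\to\infty}f(q)\,q\,\|q\alpha_1\|\cdots\|q\alpha_d\|>0\Bigr\},\\
\Mad^*(f)&=\Bigl\{\alpha\in\IR^d;\ \liminf_{|m|\to\infty}f(\Pi(m))\,\Pi(m)\,\|m\cdot\alpha\|>0\Bigr\}.
\end{align*}
For $d=2$, Littlewood's conjecture says that $\Mad(1)$ is empty. Badziahin and Velani \cite{BV11} conjectured that $\Mad((\lp)^\lambda)$ remains empty for $\lambda<1$, and that $\Mad(\lp)$ has Hausdorff dimension $2$. Widmer \cite{W} showed that a single point of $\Mad(\lp)$ would settle a question of L\^e and Vaaler. We find such points on every curved arc, and we determine exactly for which $f$ the points of $\Mad(f)$ on the arc have full dimension. Throughout, smooth means $C^\infty$, and $\dim$ is the Hausdorff dimension.

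\begin{theorem}\label{thmcurve}
Let $\mathcal C\subset\IR^2$ be a smooth curve whose curvature is not identically zero, and let $f:\IN\to(0,\infty)$ be non-decreasing.
\begin{enumerate}
\item[(a)] If $\liminf f(q)/\log q>0$ then $\dim\bigl(\mathcal C\cap\Mad(f)\cap\Mad^*(f)\bigr)=1$.
\item[(b)] If $\liminf f(q)/\log q=0$ then $\dim\bigl(\mathcal C\cap\Mad(f)\bigr)\leq1-\kappa_0$, where $\kappa_0>0$ is an absolute constant.
\end{enumerate}
\end{theorem}

Foliating the plane by curves gives conjecture (L2) of \cite{BV11}.

\begin{corollary}\label{corplane}
For $d=2$ the set $\Mad(\lp)\cap\Mad^*(\lp)$ has dimension $2$.
\end{corollary}

In the plane, Einsiedler, Katok and Lindenstrauss \cite{EKL} proved $\dim\Mad(1)=0$. Full dimension was obtained by Bugeaud and Moshchevitin \cite{BM} for $f(q)=(\lp q)^2$, and by Badziahin \cite{Ba} for $f(q)=\lp q\,\lp\lp q$. Fregoli and Kleinbock \cite{FK} extended the latter result to $\IR^d$, with the function
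$$f_d(q)=(\lp q)^{d-1}\lp\lp q.$$
These constructions fix all coordinates but one, and so they do not apply when the coordinates depend on each other. For ordinary and weighted badly approximable points, the passage to dependent coordinates is a problem of Davenport. It was solved for planar curves by Badziahin and Velani \cite{BV14}, and for analytic non-degenerate manifolds by Beresnevich \cite{Be}.

In the multiplicative case, the best results on manifolds that we know of are metric. The convergence theorems of Beresnevich, Datta and Yang \cite{BDY} and of Chow, Srivastava, Technau and Yu \cite{CSTY} place almost every point of a non-degenerate manifold in $\Mad((\lp)^\lambda)$ for $\lambda>d$. On planar curves the measure drops to zero at $\lambda=2$, see \cite{div}. Our second theorem gains a logarithm in every dimension. A smooth submanifold of $\IR^d$ is non-degenerate at a point if the partial derivatives of a local parameterisation at that point, of all positive orders, span $\IR^d$.

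\begin{theorem}\label{thmmanifold}
Let $d\geq2$, and let $\mathcal M\subset\IR^d$ be a smooth submanifold that is non-degenerate at some point. Then
$$\dim\bigl(\mathcal M\cap\Mad(f_d)\cap\Mad^*(f_d)\bigr)=\dim\mathcal M.$$
\end{theorem}

Next we turn to the question of L\^e and Vaaler \cite{LV}. They proved the lower bound in (\ref{LVsum}) below for all irrational $\alpha,\beta$, and asked whether the upper bound holds for any pair. Our construction handles countably many curves at once, and this gives an answer for all independent pairs in a field.

\begin{corollary}\label{corsum}
There is a set of transcendental numbers $\xi\in\IR$, of dimension $1$, with the following property. If $\alpha,\beta\in\IQ(\xi)$ and $1,\alpha,\beta$ are linearly independent over $\IQ$, then $(\alpha,\beta)\in\Mad(\lp)\cap\Mad^*(\lp)$, and for $Q\geq1$
\begin{equation}\label{LVsum}
\sum_{1\leq q\leq Q}\bigl(\|q\alpha\|\cdot\|q\beta\|\bigr)^{-1}\asymp_{\alpha,\beta}Q(\lp Q)^2.
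\end{equation}
\end{corollary}

Let us describe the proofs. We use a Cantor construction in the style of \cite{PS,BV11,Be}. At scale $2^{-n}$ there are about $n^{d-1}$ lattices that must not have short vectors. As in \cite{W} we count lattice points after applying a diagonal flow, and as in \cite{Ba,FK} the simultaneous and the dual conditions control each other. From \cite{Be,BNY} we borrow the use of coordinates adapted to the tangent, and of a global estimate from \cite{BKM}. Each condition has to be anticipated about $\log n$ steps in advance, and this delay causes the factor $\log\log q$.

To remove the delay for $d=2$ we merge the conditions into a few subsets of the space of lattices. These sets are very irregular, but they are thick along the orbits of a copy of $\SL_2(\IR)$. By the spectral gap such a set can be avoided with a short delay, unless we start in a much smaller set of the same kind. We iterate this, and treat the last set with Yang's effective Ratner theorem \cite{Y}. That theorem concerns $\SL_3(\IR)$, and we do not remove the factor $\log\log q$ for $d\geq3$. Our results also leave open the emptiness part of the conjecture in \cite{BV11}, which contains Littlewood's conjecture.

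\section{Prerequisites}\label{prereq}
Implied constants may depend on $d$ and on the curve under consideration. We write $\Lambda^*$ for the dual of a lattice $\Lambda$, and $\lambda_1(\Lambda)$ for the length of its shortest non-zero vector.

\begin{lemma}\label{gon}
Let $\Lambda$ be a lattice of rank $k\geq2$ in $\IR^k$. Put $Z=\prod[-r_i,r_i]$, $Z^*=\prod[-1/r_i,1/r_i]$ and $\nu=r_1\cdots r_k/\det\Lambda$.
\begin{enumerate}
\item[(a)] If $\Lambda^*\cap Z^*=\{0\}$ then $|\Lambda\cap Z|\ll_k\nu$.
\item[(b)] If $\Lambda\cap Z\neq\{0\}$ then $\Lambda^*\cap c_k\nu^{1/(k-1)}Z^*\neq\{0\}$, where $c_k\geq1$ depends only on $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mu_i$ be the successive minima of $(Z,\Lambda)$, and let $\mu_1^*$ be the first minimum of $(Z^*,\Lambda^*)$. The theorems of Minkowski and Mahler \cite[Chapter VIII]{Ca} give $\mu_1\cdots\mu_k\asymp1/\nu$ and $\mu_k\mu_1^*\asymp1$. In (a) we have $\mu_k\ll1$, and so $|\Lambda\cap Z|\ll\prod(1+1/\mu_i)\ll\nu$. In (b) we have $\mu_1\leq1$, and so $\mu_k^{k-1}\gg1/\nu$.
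\end{proof}

The Wronskian of a smooth map $\varphi=(\varphi_1,\dots,\varphi_d)$ of one variable is $\det(\varphi_i^{(j)})_{1\leq i,j\leq d}$. For $m\in\IZ^{d+1}$ put $P_m=m_0+m_1\varphi_1+\dots+m_d\varphi_d$. The next lemma is \cite[Theorem 1.4]{BKM}, with the bound on $m_1$ sent to infinity.

\begin{lemma}\label{bkm}
Suppose the Wronskian of $\varphi$ has no zero on the compact interval $I$. Let $0<R_0\leq1$, $R_1>0$, $R_2,\dots,R_d\geq1$ and $R_0\cdots R_d\leq1$. Then the set of $x\in I$ for which
$$|P_m(x)|<R_0,\qquad|P_m'(x)|<R_1,\qquad|m_j|<R_j\quad(2\leq j\leq d)$$
has a solution $m\neq0$ is of measure $\ll\max\{R_0,(R_0\cdots R_d)^{1/(d+1)}\}^{1/(2d-1)}$.
\end{lemma}

We use coordinates $y_0,\dots,y_d$ on $\IR^{d+1}$, and we let $H=\SL_2(\IR)$ act on $(y_0,y_1)$. It contains the flows
$$a_T(y_0,y_1)=(2^{-T/2}y_0,2^{T/2}y_1),\qquad u_s(y_0,y_1)=(y_0,y_1+sy_0),$$
and $a_Tu_s=u_{2^Ts}a_T$. Our boxes are
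$$Z(v,r)=[-2^{-v/2},2^{-v/2}]^2\times[-r,r]^{d-1}.$$

In the rest of this section $d=2$. Let $X$ be the space of unimodular lattices in $\IR^3$, with its invariant probability measure $\mu$, which is preserved by $\Lambda\mapsto\Lambda^*$. For a Borel set $Z\subset\IR^3$, Siegel's mean value theorem and \cite[Theorem 2.2]{AM} give
\begin{equation}\label{siegel}
\mu\{\Lambda;\ \Lambda\cap Z\not\subset\{0\}\}\leq\Vol Z,\qquad\mu\{\Lambda;\ \Lambda\cap Z\subset\{0\}\}\ll1/\Vol Z.
\end{equation}
The flow $b_j=\operatorname{diag}(2^{-j/2},2^{-j/2},2^j)$ commutes with $H$. Writing $|g|$ for the operator norm, we set
\begin{gather*}
H_T=\{h\in H;\ |h|^2\leq2^T\},\qquad\Omega_\rho=\{g\in\SL_3(\IR);\ |g^{\pm1}-1|\leq\rho\},\\
U_\rho=\Omega_\rho H_2.
\end{gather*}
For $T\geq1$ the Haar measure of $H_T$ is $\asymp2^T$. Note that $u_s\in H_2$ for $|s|\leq1$, and $u_s\notin H_2$ for $|s|\geq2$.

For $\rho\leq1$ we have $U_\rho^3\subset\Omega_{C\rho}H_6$ with an absolute constant $C$. We cover $H_6$ by finitely many translates $h_iH_2$, and each $h_i^{-1}\Omega_{C\rho}h_i$ by boundedly many left translates of $\Omega_\rho$. Thus $U_\rho^3$ is covered by boundedly many left translates of $U_\rho$. Hence, uniformly for closed $B\subset X$ and $0<\rho\leq1$,
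\begin{equation}\label{doubling}
\mu(U_\rho^3B)\ll\mu(U_\rho B).
\end{equation}

Let $M_TF(\Lambda)$ be the mean value of $F(h\Lambda)$ over $h\in H_T$.

\begin{lemma}\label{gap}
For $T\geq1$ and $F\in L^2(X)$ we have $\|M_TF-\int F\,d\mu\|_2\ll2^{-T/3}\|F\|_2$.
\end{lemma}
\begin{proof}
Consider $H\ltimes\IR^2\subset\SL_3(\IR)$. By Moore's ergodicity theorem, no non-zero $L^2$-function of mean zero is fixed by $\IR^2$. Hence the representation of $H$ on these functions is tempered \cite[Chapter V, Theorem 3.3.1]{HT}. In particular, matrix coefficients of $\operatorname{SO}(2)$-invariant unit vectors are bounded by the Harish-Chandra function, which is $\ll|h|^{-2/3}$. As $H_T$ is invariant under $\operatorname{SO}(2)$ on both sides, it suffices to average this bound over $H_T$.
\end{proof}

In our notation, Yang's theorem \cite[Theorem 1.3]{Y} reads as follows. There are $\eta_0>0$ and a Sobolev norm $\mathcal S$ such that, for all large $T$ and all $\Lambda\in X$, either
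\begin{equation}\label{yang}
\Bigl|\int_{-1/2}^{1/2}F(a_Tu_s\Lambda)\,ds-\int F\,d\mu\Bigr|\ll2^{-\eta_0T}\mathcal S(F)\qquad\text{for all }F\in C_c^\infty(X),
\end{equation}
or $b_j\Lambda$ or its dual has $\lambda_1<2^{-|j|}$ for some real $j$ with $0.99T\leq3|j|\leq1.01T$.

We call $\Lambda$ \emph{$T$-regular} if $b_j\Lambda$ and its dual have $\lambda_1\geq2^{-T/4}$ for all integers $|j|\leq T$.

\begin{lemma}\label{top}
There is an absolute integer $K\geq1$ with the following property. Let $L\in\IN$, $T=KL$ and $\rho=2^{-18L}$. Let $\Lambda$ be $T$-regular, let $B\subset X$ be closed, and put $B^+=\Omega_\rho\{u_s;\ |s|\leq1\}\Omega_\rho B$. Then $\{s\in[-1,1];\ a_Tu_s\Lambda\in\Omega_\rho B\}$ is covered by $O(2^T(\mu(B^+)+2^{-L}))$ intervals of length $2^{-T}$.
\end{lemma}
\begin{proof}
Let $F$ be the convolution of the indicator function of $\{\lambda_1\geq2^{-L}\}\setminus B^+$ with a standard smooth probability density supported in $\Omega_\rho$. Then $0\leq F\leq1$, and $\int(1-F)\,d\mu\ll\mu(B^+)+2^{-L}$ by (\ref{siegel}). The support of $F$ lies in $\{\lambda_1\geq2^{-L-1}\}$, and its derivatives of any fixed order are at most $2^{O(L)}$. Hence $\mathcal S(F)\leq2^{O(L)}$.

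If $K$ is large, regularity rules out the second alternative of Yang's theorem for the four lattices $u_{\pm1/2}\Lambda$, $u_{\pm3/2}\Lambda$, and the error in (\ref{yang}) is $\ll2^{-L}$. Therefore
$$\int_{-2}^2\bigl(1-F(a_Tu_s\Lambda)\bigr)\,ds\ll\mu(B^+)+2^{-L}.$$
The integrand equals $1$ on the $2^{-T}$-neighbourhood of the set to be covered, and the lemma follows.
\end{proof}

\section{Removing obstacles}\label{obstacles}
Let $\delta=(\delta_n)_{n\geq1}$ be either a constant sequence with value in $(0,1)$, or the sequence $\delta_n=1/\log_2(n+1)$. The following notion is a variant of the Cantor-rich sets of \cite{Be}.

An \emph{obstacle} is a set $E\subset\IR$ together with a \emph{level} $n\in\IN$, a \emph{delay} $T\in\{1,\dots,n\}$ and a \emph{weight} $p>0$. A \emph{system} is a countable family of obstacles in which every member has the following property:
\begin{quote}
if $x_0\in\IR$ lies in no obstacle of level at most $n-T$, then $E\cap[x_0-2^{T-n},x_0+2^{T-n}]$ is covered by at most $p2^T$ intervals of length $2^{-n}$.
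\end{quote}
The \emph{cost} of an obstacle is
$$\delta_n^{-1}\,p\,2^{\delta_{n-T+1}+\dots+\delta_n}.$$
The cost of a system is the supremum, over $n$, of the total cost of its obstacles of level $n$. A set is \emph{$\delta$-thin} if it can be covered by systems of arbitrarily small cost.

A countable union of systems is a system, so countable unions of $\delta$-thin sets are $\delta$-thin. A set covered by $p2^n$ intervals of length $2^{-n}$ may be added to any system, with level $n$, delay $n$ and weight $p$. We call such an obstacle \emph{global}. In particular, countable sets are $\delta$-thin.

\begin{lemma}\label{thin}
Let $S$ be $\delta$-thin.
\begin{enumerate}
\item[(a)] If $\psi:\IR\to\IR$ is a bi-Lipschitz bijection then $\psi^{-1}(S)$ is $\delta$-thin.
\item[(b)] For every interval $J$ of positive length, $\dim(J\setminus S)\geq1-\lim\delta_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
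(a) Let $2^k$, with $k\in\IN$, be a Lipschitz constant for $\psi$ and $\psi^{-1}$. Replace each obstacle $(E,n,T,p)$ by $(\psi^{-1}E,n+k,T,4^kp)$. The result is a system, and the cost grows by a factor $O_k(1)$.

(b) By (a) we may take $J=[0,1]$. Suppose $\dim(J\setminus S)<s<1-\lim\delta_n$. An interval of length $2^{-n}$ is a global obstacle of cost $\ll_{s,\delta}2^{-sn}$. Hence $J\setminus S$ is $\delta$-thin, and so $J$ is covered by a system of cost at most $1/6$.

Put $\mathcal K_0=\{J\}$. Let $\mathcal K_n$ consist of those closed halves of intervals in $\mathcal K_{n-1}$ that meet no obstacle of level $n$, and let $k_n$ be their total length. We show by induction that $k_n\geq2^{-\delta_n}k_{n-1}$. Inside an interval of $\mathcal K_{n-T}$, an obstacle $(E,n,T,p)$ meets at most $3p2^T$ dyadic intervals of length $2^{-n}$. So the length it removes is at most
$$3pk_{n-T}\leq3p\,2^{\delta_{n-T+1}+\dots+\delta_{n-1}}k_{n-1}.$$
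Summing over the obstacles of level $n$ gives $k_n\geq(1-\delta_n/2)k_{n-1}\geq2^{-\delta_n}k_{n-1}$. Thus no $\mathcal K_n$ is empty. By compactness some point of $J$ lies in no obstacle, a contradiction.
\end{proof}

\section{Moving along the curve}\label{flows}
Let $I$ be a compact interval, and let $\varphi=(\varphi_1,\dots,\varphi_d)$ be smooth near $I$, with $\varphi_1(x)=x$ and with Wronskian non-zero on $I$. For $w=(w_2,\dots,w_d)\in\IZ_{\geq0}^{d-1}$ put
$$\sigma=w_2+\dots+w_d,\qquad N(w)=\sigma+2\max_jw_j.$$
A pair $(n,w)$ with $n\in\IN$ is \emph{admissible} if $N(w)\leq(1+1/d)n$. Each $n$ occurs in $O(n^{d-1})$ admissible pairs. For $(q,p_1,\dots,p_d)\in\IZ^{d+1}$ set
$$\ell_1(x)=qx-p_1,\qquad\ell_j(x)=q\varphi_j(x)-p_j-\varphi_j'(x)\ell_1(x)\quad(2\leq j\leq d).$$
Let $\Lambda(x;n,w)$ be the unimodular lattice formed by the vectors
$$\bigl(2^{-(n+\sigma)/2}q,\ 2^{(n-\sigma)/2}\ell_1(x),\ 2^{w_2}\ell_2(x),\dots,2^{w_d}\ell_d(x)\bigr).$$
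Since $m_0q+\sum_im_ip_i=P_mq-P_m'\ell_1-\sum_{j\geq2}m_j\ell_j$, its dual consists of the vectors
\begin{equation}\label{dual}
\bigl(2^{(n+\sigma)/2}P_m(x),\ -2^{-(n-\sigma)/2}P_m'(x),\ -2^{-w_2}m_2,\dots,-2^{-w_d}m_d\bigr).
\end{equation}
The next lemma does not use the condition on the Wronskian.

\begin{lemma}\label{move}
Let $(n,w)$ be admissible, and let $0\leq T\leq n/4$ be an integer. Suppose $x_0$ and $x=x_0+2^{T-n}s$ lie in $I$, with $|s|\leq1$. Then
$$\Lambda(x;n,w)=g\,a_Tu_s\Lambda(x_0;n-T,w),\qquad|g^{\pm1}-1|\ll2^{-n/4},$$
and this identity matches the vectors that come from the same $(q,p_1,\dots,p_d)$.
\end{lemma}
\begin{proof}
The coordinates $y_0$ and $y_1$ agree without $g$. For $j\geq2$ and $h=x-x_0$,
$$\ell_j(x)-\ell_j(x_0)=\bigl(\varphi_j(x)-\varphi_j(x_0)-h\varphi_j'(x_0)\bigr)q-\bigl(\varphi_j'(x)-\varphi_j'(x_0)\bigr)\ell_1(x).$$
So $g-1$ has non-zero entries only in the positions $(j,0)$ and $(j,1)$ with $j\geq2$, and they are $\ll2^{2T-(3n-N(w))/2}\leq2^{-n/4}$.
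\end{proof}

We call a vector of $\Lambda(x;n,w)$ \emph{trivial} if $q=p_1=0$. In the dual lattice only $0$ is called trivial. For $v\geq0$ let $E(n,w,v)$ be the set of $x\in I$ for which $\Lambda(x;n,w)$ or its dual has a non-trivial vector in $Z(v,1+1/n)$. A non-zero trivial vector has $|y_j|\geq1$ for some $j\geq2$. Hence
\begin{equation}\label{empty}
x\in I\setminus E(n,w,v)\ \Longrightarrow\ \bigl(\Lambda(x;n,w)\cup\Lambda(x;n,w)^*\bigr)\cap Z(v,1/2)=\{0\}.
\end{equation}

Now let $f$ be $\lp$ or $f_d$. Let $S(f)$ be the set of $x\in I$ such that, for every $c>0$, one of the following has infinitely many solutions:
\begin{align}
f(q)\,q\prod_i\|q\varphi_i(x)\|&<c,&\|qx\|&=\min_i\|q\varphi_i(x)\|,&q&\in\IN;\label{sim}\\
f(\Pi(m))\,\Pi(m)\,\|m\cdot\varphi(x)\|&<c,&|m_1|&=\max_i|m_i|,&m&\in\IZ^d.\label{lin}
\end{align}

\begin{lemma}\label{dictionary}
Let $x\in S(f)$ and $A\geq1$. Then there are pairs $(n,w)$ with $n\to\infty$ and $N(w)\leq n+o(n)$ such that $x\in E(n,w,v)$, where $2^v=Af(2^n)$.
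\end{lemma}
\begin{proof}
Take $c<1$ small in terms of $A$. First let $q$ be a large solution of (\ref{sim}). Put $\eta_i=\max\{\|q\varphi_i(x)\|,\tau\}$, with $\tau\in(0,1]$ chosen so that $q\eta_1\cdots\eta_d=c/f(q)$. Then $c/(qf(q))\leq\eta_1\leq\eta_j\leq1$. We can choose the $p_i$ so that $|\ell_1|\leq\eta_1$ and $|\ell_j|\leq\min\{1,C\eta_j\}$, where $C$ depends only on $\varphi$ and $I$. Hence there are integers $w_j\geq0$ with $|\ell_j|\leq2^{-w_j}$ and $\eta_j\leq2^{-w_j}\ll\eta_j$.

Put $n=\lceil\log_2(q/\eta_1)\rceil$, so that $q\leq2^n\leq q^3$. The corresponding vector of $\Lambda(x;n,w)$ is non-trivial and satisfies
\begin{equation}\label{short}
|y_0|,|y_1|\ll\bigl(c/f(2^n)\bigr)^{1/2},\qquad|y_j|\leq1\quad(j\geq2).
\end{equation}
Moreover, $2^{N(w)}\leq\eta_1^{-2}(\eta_2\cdots\eta_d)^{-1}\leq2^nf(q)/c$.

Next let $m$ be a large solution of (\ref{lin}), and put $\Pi=\Pi(m)$ and $\eta=c/(\Pi f(\Pi))$. For a suitable $m_0$ we have $|P_m(x)|<\eta$ and $|P_m'(x)|\ll|m_1|$. Put $w_j=\lceil\log_2\max\{1,|m_j|\}\rceil$ and $n=\lceil\log_2(|m_1|/\eta)\rceil$. Then $\Pi\leq2^n\leq\Pi^3$, the vector (\ref{dual}) satisfies (\ref{short}), and $2^{N(w)}\ll|m_1|\Pi\leq2^n$.
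\end{proof}

\begin{lemma}\label{reduction}
Fix $d$, $f$ and $\delta$, and suppose $S(f)$ is $\delta$-thin for all $I$ and $\varphi$ as above. Let $J\subset\IR$ be open, and let $\psi:J\to\IR^d$ be smooth with nowhere vanishing Wronskian. Then $\{x\in J;\ \psi(x)\notin\Mad(f)\cap\Mad^*(f)\}$ is $\delta$-thin.
\end{lemma}
\begin{proof}
The zeros of each $\psi_i'$ have finite order, so there are only countably many. It thus suffices to treat a compact interval on which no $\psi_i'$ vanishes. There, each $\psi_i$ extends to a bi-Lipschitz bijection of $\IR$. Sorting solutions by the index that attains the minimum in (\ref{sim}) or the maximum in (\ref{lin}), we write our set as a union of $d$ sets. The $i$-th one takes the form $S(f)$ once we permute the coordinates and use $\psi_i(x)$ as the parameter. Now apply Lemma \ref{thin}(a).
\end{proof}

\section{Keeping the orbits out of the cusp}\label{orbits}
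We need a local and a global estimate for the sets $E(n,w,v)$.

\begin{lemma}\label{local}
Let $(n,w)$ be admissible with $n$ large, let $v,v'\geq0$, and let $T\in\IN$ satisfy $v+3v'\leq T\leq n/4$. If $x_0\in I\setminus E(n-T,w,v')$, then $E(n,w,v)\cap[x_0-2^{T-n},x_0+2^{T-n}]$ is covered by $O(2^{T-v})$ intervals of length $2^{-n}$.
\end{lemma}
\begin{proof}
Put $\Lambda=\Lambda(x_0;n-T,w)$, $R=2^{1+(T-v)/2}$ and $x=x_0+2^{T-n}s$. Suppose $\Lambda(x;n,w)$ has a non-trivial vector in $Z(v,1+1/n)$. The error $O(2^{-n/4})$ in Lemma \ref{move} is smaller than both $2^{-v/2}$ and $1/(n-T)-1/n$. So $\Lambda$ has a non-trivial vector $z$ with
\begin{equation}\label{z}
|z_0|\leq R,\qquad|z_1+sz_0|\leq2^{-T}R,\qquad|z_j|\leq1+1/(n-T)\quad(j\geq2).
\end{equation}
Put $r(z)=\max\{|z_0|,|z_1|\}$. Then $r(z)\leq2R$, and the hypothesis on $x_0$ gives $r(z)>2^{-v'/2}$. For given $z$, the $s\in[-1,1]$ satisfying (\ref{z}) form an interval of length $\ll2^{-T}R/r(z)$. It is covered by $O(R/r(z))$ intervals of length $2^{-T}$.

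By (\ref{empty}) and Lemma \ref{gon}(a), for every $r\geq2^{v'/2}$ there are $O(r^2)$ such vectors with $r(z)\leq r$. Summing over dyadic ranges we get
$$\sum_zR/r(z)\ll2^{3v'/2}R+R^2\ll2^{T-v}.$$
A vector of the dual lattice leads to $z\in\Lambda^*$ satisfying (\ref{z}) with $(z_1,-z_0)$ in place of $(z_0,z_1)$. The same count applies.
\end{proof}

\begin{lemma}\label{global}
There is $\kappa>0$, depending only on $d$, such that for admissible $(n,w)$ and $0\leq v\leq n/4$ the set $E(n,w,v)$ is covered by $O(2^{n-\kappa v})$ intervals of length $2^{-n}$.
\end{lemma}
\begin{proof}
We may assume that $v$ is large. It suffices to show that the $x\in I$ within $2^{-n}$ of $E(n,w,v)$ form a set of measure $\ll2^{-\kappa v}$. For such $x$, Lemma \ref{move} with $T=0$ shows that $\Lambda=\Lambda(x;n,w)$ or $\Lambda^*$ has a non-trivial vector $y$ in $3Z(v,1)$.

We claim that $\Lambda^*$ has a non-zero point in one of two boxes $\prod[-t_i,t_i]$ that do not depend on $x$ and satisfy
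$$t_0\ll2^{v/2},\qquad t_j\geq2^{-w_j}\quad(j\geq2),\qquad t_0\cdots t_d\ll2^{-v/(2d)^d}.$$
In view of (\ref{dual}), the lemma then follows from Lemma \ref{bkm} with $R_0=2t_02^{-(n+\sigma)/2}$, $R_1=2t_12^{(n-\sigma)/2}$ and $R_j=2t_j2^{w_j}$.

If $y\in\Lambda^*$ we take the box $3Z(v,1)$. Suppose $y\in\Lambda$. Among the $d$ numbers $v_1=v(2d)^{-i}$, $0\leq i<d$, there is one for which $(v_1/(2d),v_1]$ contains no $w_j$. Delete the coordinates $j\geq2$ with $w_j\leq v_1$. This projects $\Lambda$ onto a lattice $\Lambda'\subset\IR^k$ whose determinant $D$ is the product of $2^{-w_j}$ over the deleted $j$. Thus $D\geq2^{-v_1/2}$. The dual of $\Lambda'$ consists of the points of $\Lambda^*$ whose deleted coordinates vanish.

As $y$ is non-trivial, its projection is non-zero. It lies in the box with $r_0=r_1=3(2^{-v_1/2}D)^{1/2}$ and all other $r_j=3$, for which $\nu=3^k2^{-v_1/2}$. Lemma \ref{gon}(b) yields a non-zero point of $\Lambda^*$ in the box with $t_i=c_k\nu^{1/(k-1)}/r_i$ for the remaining indices and $t_j=2^{-w_j}$ for the deleted ones. Here $t_0\ll2^{v_1/2}$, and $t_j\geq2^{-v_1/2}\geq2^{-w_j}$ for the remaining $j\geq2$. Finally, $t_0\cdots t_d\ll\nu^{1/(k-1)}\ll2^{-v_1/(2d)}$. This proves the claim.
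\end{proof}

Put $\theta=(2d+1)/(2d+2)$ and $\delta^*=\min\{1/24,\kappa/(128(d+1))\}$. For each $w$ we shall start from the global estimate, with $v$ proportional to $n$, and then let the local estimate lower $v$ step by step.

\begin{proposition}\label{aux}
Suppose $\lim\delta_n\leq\delta^*$. Let $V(n,w)\geq1$ be non-decreasing in $n$, and suppose $V(n,w)/\lp n$ is bounded on admissible pairs. Then for all large $N_0$ there is a system that contains $E(n,w,V(n,w))$, with level $n$, whenever $n\geq\max\{N_0,\theta N(w)\}$. As $N_0\to\infty$, its cost is at most
\begin{equation}\label{cost}
o(1)+C\sup_{n\geq N_0/2}\ \delta_n^{-1}\sum_{w:\ (n,w)\text{ admissible}}2^{-(1-12\delta_n)V(n,w)},
\end{equation}
where $C$ depends only on $\varphi$ and $I$.
\end{proposition}
\begin{proof}
With $k=\lfloor N_0/2\rfloor$, we first include the closed $2^{-k}$-neighbourhood of the endpoints of $I$ as a global obstacle of level $k$. Its cost is $o(1)$. For obstacles $E\subset I$ with $n-T\geq N_0/2$, we then need to consider only points $x_0\in I$.

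Write $N=\max\{N(w),N_0\}$. For every $w$ and every $n\geq dN/(d+1)$ we include $E(n,w,v)$ with level $n$, where
$$v=v(n,w)=\max\{V(n,w),\ (\theta N-n)/16\}.$$
These pairs are admissible, and $v=V$ for $n\geq\theta N$. Put $T=\lceil5v\rceil\leq6v$. Since $\theta N-n\leq N/(2d+2)\leq n/4$ and $N_0$ is large, we have $v\leq n/64$ and $T\leq n/10$.

Suppose first that $n-T\geq dN/(d+1)$. Then $v'=v(n-T,w)\leq v+T/16$, and so $v+3v'\leq T$. By Lemma \ref{local} we can give our obstacle the delay $T$ and a weight $\ll2^{-v}$. As $\delta_{n-T+1}\leq2\delta_n$, its cost is $\ll\delta_n^{-1}2^{-(1-12\delta_n)v}$. Since $v\geq V$, these obstacles account for the second term in (\ref{cost}).

Otherwise $n\leq10N/9$. Hence $v\leq N/(32(d+1))$ and $T\leq N/(4(d+1))$. This gives $\theta N-n\geq N/(4(d+1))$, and therefore $v\geq n/(64(d+1))$. By Lemma \ref{global} our set is a global obstacle of weight $\ll2^{-2\delta^*n}$. There are $O(n^{d-1})$ of these at level $n$, and their total cost is $o(1)$.
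\end{proof}

\section{Proof of Theorem \ref{thmmanifold}}
Take $\delta_n=1/\log_2(n+1)$ and $2^{V(n,w)}=An^{d-1}\log_2(n+1)$, with $A\geq2$. By Lemma \ref{dictionary}, the system of Proposition \ref{aux} covers $S(f_d)$. For $n$ large in terms of $A$ we have $\delta_nV\leq d$, and so (\ref{cost}) is $o(1)+O(1/A)$. Hence $S(f_d)$ is $\delta$-thin. By Lemmas \ref{reduction} and \ref{thin}(b), the set $\psi^{-1}(\Mad(f_d)\cap\Mad^*(f_d))$ has dimension $1$ for every smooth curve $\psi$ with nowhere vanishing Wronskian.

We finish with a fibering argument, as in \cite{Be,CSTY}. Let $k=\dim\mathcal M$, and let $\Phi$ be a local parameterisation whose derivatives at $0$ of orders $1$ to $l$ span $\IR^d$. Put
$$\gamma(s)=(s^{e_1},\dots,s^{e_k}),\qquad e_i=(l+1)^k+(l+1)^{i-1}.$$
The monomials of degree at most $l$ turn into distinct powers of $s$, and all other monomials turn into higher powers. So the Taylor series of the $(\Phi_i\circ\gamma)'$ are linearly independent. Hence the Wronskian of $\Phi\circ\gamma$ is non-zero at some small $s_0\neq0$.

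The map $(s,z)\mapsto\gamma(s)+(0,z)$, with $z\in\IR^{k-1}$, is a diffeomorphism near $(s_0,0)$. For small $z$, the Wronskian of $s\mapsto\Phi(\gamma(s)+(0,z))$ has no zero near $s_0$. So each of these curves meets $\Mad(f_d)\cap\Mad^*(f_d)$ in a set of dimension $1$. Marstrand's slicing lemma \cite[Corollary 7.12]{Fa} now gives dimension $k$. \qed

\section{Applying the spectral gap}\label{spectral}
From now on $d=2$. Then $w$ is an integer, $N(w)=3w$, $\theta=5/6$, and
\begin{equation}\label{shift}
\Lambda(x;n+i,w+j)=a_ib_j\Lambda(x;n,w).
\end{equation}
The first lemma says that a set which is small after thickening along $H$ is unlikely to be hit, unless we start in a much smaller set. Its use of Chebyshev's inequality resembles the construction of generic points in \cite{EMV}. It is essential that the delay $T$ does not depend on $\rho$.

\begin{lemma}\label{step}
There is an absolute constant $t^*$ with the following property. Let $t\geq t^*$ be an integer, let $0<\rho\leq1$, and put $T=4t$ and $\rho'=2^{-2T}\rho$. Suppose $B\subset X$ is closed and $\mu(U_\rho B)\leq2^{-t}$. Then there is a closed set $B'\subset X$ with $\mu(U_{\rho'}B')\leq2^{-2t}$ such that, for $\Lambda\notin B'$, the set
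\begin{equation}\label{hit}
\{s\in[-1,1];\ a_Tu_s\Lambda\in\Omega_\rho B\}
\end{equation}
is covered by at most $4\cdot2^{T-t/2}$ intervals of length $2^{-T}$.
\end{lemma}
\begin{proof}
Let $B'$ be the set of $\Lambda$ for which (\ref{hit}) contains at least $2^{T-t/2}$ points $s_i$ with mutual distances at least $2^{1-T}$. Then $B'$ is closed, and the covering statement is clear.

Take $\Lambda'=gh\Lambda$ with $\Lambda\in B'$, $g\in\Omega_{\rho'}$ and $h\in H_2$. Put $h_i=a_Tu_{s_i}h^{-1}\in H_{T+4}$. Then $h_igh_i^{-1}\in\Omega_\rho$, and so
$$H_1h_i\Lambda'=H_1(h_igh_i^{-1})a_Tu_{s_i}\Lambda\subset U_\rho^3B.$$
The sets $H_1h_i$ lie in $H_{T+5}$. They are pairwise disjoint, because $h_ih_j^{-1}=u_{2^T(s_i-s_j)}\notin H_2$ for $i\neq j$. Hence the indicator function $F$ of $U_\rho^3B$ satisfies
$$M_{T+5}F\gg2^{-t/2}\qquad\text{on }U_{\rho'}B'.$$
By (\ref{doubling}) we have $\|F\|_2^2=\int F\,d\mu\ll2^{-t}$. For large $t$, Chebyshev's inequality and Lemma \ref{gap} therefore give
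$$\mu(U_{\rho'}B')\ll2^t\cdot2^{-2T/3}\cdot2^{-t}=2^{-8t/3}.$$
This proves the lemma.
\end{proof}

The second lemma is a form of the expander hitting estimate of \cite{AKS}. It is needed only for part (b) of Theorem \ref{thmcurve}.

\begin{lemma}\label{stay}
There are absolute constants $R\in\IN$ and $\varepsilon>0$ such that, for closed $Y\subset X$ with $\mu(H_3Y)\leq\varepsilon$, the set $D_k=\{\Lambda;\ a_{iR}\Lambda\in Y\text{ for }1\leq i\leq k\}$ has measure $\ll2^{-k}$.
\end{lemma}
\begin{proof}
Let $F_k(\Lambda)$ be the measure of $\{s\in[0,1);\ u_s\Lambda\in D_k\}$, so that $\mu(D_k)=\int F_k\,d\mu$. For integers $0\leq e<2^R$ put $g_e=a_Ru_{e2^{-R}}$. If $s=2^{-R}(e+s')$ then $a_Ru_s=u_{s'}g_e$. Hence
$$F_k(\Lambda)\leq2^{-R}\sum_e\mathbf 1_{H_2Y}(g_e\Lambda)F_{k-1}(g_e\Lambda).$$
Let $\chi$ be the indicator function of $H_3Y$. Put $G_0=1$ and $G_k=CM_{R+4}(\chi G_{k-1})$, with a large absolute constant $C$. We claim that $F_k(\Lambda)\leq G_k(h\Lambda)$ for all $h\in H_1$. By induction, the term with index $e$ is at most the mean of $(\chi G_{k-1})(h'h\Lambda)$ over $h'\in H_1g_eh^{-1}$. These sets lie in $H_{R+4}$, and no point belongs to more than two of them. This proves the claim.

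By Lemma \ref{gap}, the operator $\chi M_{R+4}\chi$ on $L^2(X)$ has norm at most $\varepsilon+O(2^{-R/3})$. We choose $R$ and $\varepsilon$ so that this is at most $1/(2C)$. Then $\int G_k\,d\mu\ll2^{-k}$.
\end{proof}

Finally, let $0\leq j,v\leq L$ and $\rho=2^{-2L}$. Then $b_jU_\rho b_j^{-1}\subset U_{2^{-L/2}}$, and hence
\begin{equation}\label{stable}
gZ(v,1)\subset9Z(v,1)\qquad\text{for }g\in b_jU_\rho b_j^{-1}.
\end{equation}
The same inclusion holds for the inverse of $g$ and for its inverse transpose.

\section{Proof of Theorem \ref{thmcurve}}
Part (a) follows from the next proposition and Lemmas \ref{reduction} and \ref{thin}(b). We apply them to an arc of $\mathcal C$ with non-zero curvature, and let $\delta$ tend to $0$.

\begin{proposition}\label{critical}
For $d=2$ and every constant $0<\delta\leq\min\{\delta^*,1/(2K)\}$, the set $S(\lp)$ is $\delta$-thin.
\end{proposition}
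\begin{proof}
Fix a power of two $\eta$ with $(K+8)\eta\leq1/100$. Let $A$ be large, and let $N_0$ be large in terms of $A$, $\delta$ and the curve. Let $\mathcal A$ be the system of Proposition \ref{aux} for
$$2^{V(n,w)}=A(w+1)^3.$$
It contains $E(n,w,V(n,w))$ for $n\geq\max\{N_0,5w/2\}$, and its cost is $\ll\delta^{-1}A^{-1/2}$. We enlarge $\mathcal A$ to a system that covers $S(\lp)$.

\emph{The sets $B_i$.} Let $k$ be an integer with $2^k\geq2N_0$, and let $W$ be a power of two with $2^{k/3-2}\leq W\leq2^k$. Put $L=\eta W$ and $2^v=A2^k$. Then $L$ is an integer and $v\leq L$. Let $B_0$ be the closed set of all $\Lambda\in X$ such that, for some integer $0\leq j<L$, the lattice $b_j\Lambda$ or its dual has a non-zero point in $Z(v,2)$. With $\rho_0=2^{-2L}$, (\ref{stable}) and (\ref{siegel}) give $\mu(U_{\rho_0}B_0)\ll L2^{-v}$. So there is an integer $t_0$ with
\begin{equation}\label{t0}
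\mu(U_{\rho_0}B_0)\leq2^{-t_0}\ll\frac{W}{A2^k},\qquad t^*\leq t_0\leq L.
\end{equation}
Put $t_i=2^it_0$, and let $h$ be the least index with $t_h\geq L$. Then $t_h\leq2L$. Put
$$T_i=4t_i\quad(i<h),\qquad T_h=KL,\qquad S_i=T_0+\dots+T_{i-1}\leq8L\quad(i\leq h).$$
Applying Lemma \ref{step} repeatedly gives closed sets $B_{i+1}=B_i'$ with
$$\mu(U_{\rho_i}B_i)\leq2^{-t_i},\qquad\rho_i=2^{-2L-2S_i}\geq2^{-18L}\qquad(0\leq i\leq h).$$

\emph{The new obstacles.} Take a multiple $w_0$ of $L$ in $[W,2W)$, and an integer $n\in[2^k,2^{k+1})$ with $w_0\leq0.35n$. For $0\leq i\leq h$ put $n_i=n-S_i$ and
$$E_i=\{x\in I;\ \Lambda(x;n_i,w_0)\in B_i\}.$$
From $E_h$ we delete all points that lie in an obstacle of $\mathcal A$ of level at most $n_h$. We give $E_i$ the level $n_i$ and the delay $T_i$. We add these obstacles to $\mathcal A$ for all choices of $k$, $W$, $w_0$ and $n$.

\emph{The weights.} We show that $E_i$ can be given a weight $\ll2^{-t_i/2}$. We have $n_i-T_i\geq n-W/100\geq0.99n$. So only points $x_0\in I$ matter, and Lemma \ref{move} applies to $(n_i,w_0)$ and $T_i$. As $18L\leq n/50$, its error $g$ lies in $\Omega_\rho$, where $\rho=2^{-18L}\leq\rho_i$. Thus, for $|s|\leq1$,
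\begin{equation}\label{transfer}
x_0+2^{T_i-n_i}s\in E_i\ \Longrightarrow\ a_{T_i}u_s\Lambda(x_0;n_i-T_i,w_0)\in\Omega_\rho B_i.
\end{equation}
Let $i<h$. If $x_0$ lies in no obstacle of level at most $n_i-T_i=n_{i+1}$, then $\Lambda(x_0;n_{i+1},w_0)\notin B_{i+1}$. By (\ref{transfer}) and Lemma \ref{step}, the weight $4\cdot2^{-t_i/2}$ will do.

Let $i=h$. Each half of the interval around $x_0$ that meets $E_h$ lies in an interval of the original radius centred in $E_h$. So, losing a factor $2$, we may assume $x_0\in E_h$. Put $n'=n_h-T_h$. For integers $|j|\leq T_h$, the number $w=w_0+j$ satisfies $0\leq w\leq1.01w_0$, and hence $n'\geq\max\{N_0,5w/2\}$. Therefore $x_0\notin E(n',w,V(n',w))$. By (\ref{empty}) and (\ref{shift}), the lattice $b_j\Lambda(x_0;n',w_0)$ and its dual have $\lambda_1\gg(AW^3)^{-1/2}$. Since $T_h=K\eta W$ and $W$ is large, $\Lambda(x_0;n',w_0)$ is $T_h$-regular. Moreover, $\mu(B_h^+)\ll2^{-t_h}\leq2^{-L}$ by (\ref{doubling}). Now (\ref{transfer}) and Lemma \ref{top} give a weight $\ll2^{-L}\leq2^{-t_h/2}$.

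\emph{The cost.} For $i<h$ the cost of $E_i$ is $\ll\delta^{-1}2^{-t_i/2+4\delta t_i}$. For $i=h$ it is $\ll\delta^{-1}2^{-L+\delta KL}$. In both cases it is $\ll\delta^{-1}2^{-t_i/4}$. A given level occurs for at most two values of $k$. Once $k$, $W$, $w_0$ and $i$ are fixed, it occurs for at most one $n$. There are $1/\eta$ choices of $w_0$ for each $W$. By (\ref{t0}), the new obstacles of one level have total cost
$$\ll\delta^{-1}\max_k\sum_{W\leq2^k}\Bigl(\frac{W}{A2^k}\Bigr)^{1/4}\ll\delta^{-1}A^{-1/4},$$
where $W$ runs over powers of two.

\emph{The covering.} Let $x\in S(\lp)$. By Lemma \ref{dictionary} there are $n\geq4N_0$ and $w\leq0.35n$ with $x\in E(n,w,\log_2(An))$. If $(w+1)^3\leq n$ then $x$ lies in an obstacle of $\mathcal A$. Otherwise choose $k$ and $W$ with $2^k\leq n<2^{k+1}$ and $W\leq w<2W$, and write $w=w_0+j$ with $L\mid w_0$ and $0\leq j<L$. These parameters lie in the ranges above, and (\ref{shift}) gives $\Lambda(x;n,w_0)\in B_0$. So $x$ lies in $E_0$ or in an obstacle of $\mathcal A$. As $A$ is arbitrarily large, this proves the proposition.
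\end{proof}

It remains to prove part (b). The curve is a countable union of graphs over one of the two axes. By symmetry it suffices to bound, for each $c>0$, the dimension of
$$S=\{x\in I;\ f(q)\,q\,\|qx\|\,\|q\varphi_2(x)\|\geq c\text{ for all }q\in\IN\}.$$
As $f$ is non-decreasing, there is a sequence of $n$ with $f(2^n)=o(n)$. We take $n$ large in this sequence.

Let $x\in S$, $0.9n\leq n'\leq n$ and $1\leq w'\leq n/5$. Consider a non-zero vector $y$ of $\Lambda(x;n',w')$ in $[-1,1]^3$. It has $0<|q|\leq2^n$, and $\|q\varphi_2(x)\|\ll2^{-w'}(|y_1|+|y_2|)$ because $n'\geq3w'$. Therefore
\begin{equation}\label{product}
|y_0y_1|\,(|y_1|+|y_2|)\gg c/f(2^n).
\end{equation}
In particular, $\Lambda(x;n',w')$ has $\lambda_1\gg n^{-1/3}$. By Lemma \ref{gon}(b) its dual has $\lambda_1\gg n^{-2/3}$.

Put $w=\lfloor n/10\rfloor$, $L=\lfloor n/(100K)\rfloor$ and $T=KL$. We have just seen that $\Lambda(x;n-T,w)$ is $T$-regular for all $x\in S$. Put $2^{-v}=A/L$, with a large absolute constant $A$. Let $Y_0$ be the closed set of lattices that have no non-zero point in the interior of any box $b_j^{-1}Z(v,1)$, for integers $0\leq j<L$. Put $Y=U_{2^{-2L}}^2Y_0$.

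By (\ref{stable}), a lattice in $H_3Y$ has no non-zero point in the interior of any box $9^{-4}b_j^{-1}Z(v,1)$. The sides of these boxes in the direction of $y_2$ halve at each step, so their union has volume $\gg L2^{-v}=A$. Hence $\mu(H_3Y)\ll1/A$ by (\ref{siegel}). We fix $A$ so that Lemma \ref{stay} applies to $Y$.

With $R$ from that lemma, let
$$B=\{\Lambda;\ a_{-iR}\Lambda\in Y_0\text{ for all integers }0\leq i\leq L/R\}.$$
For these $i$ we have $a_{-iR}B^+\subset Y$. Lemma \ref{stay} and the invariance of $\mu$ give $\mu(B^+)\ll2^{-L/R}$. On the other hand, (\ref{shift}), (\ref{product}) and $f(2^n)=o(n)$ show that $\Lambda(x;n,w)\in B$ for every $x\in S$.

Cut $I$ into $O(2^{n-T})$ intervals of length at most $2^{T-n}$. In each one that meets $S$, choose $x_0\in S$ and apply Lemmas \ref{move} and \ref{top}. We find that $S$ is covered by $O(2^{n-L/R})$ intervals of length $2^{-n}$. This holds for arbitrarily large $n$, and so $\dim S\leq1-1/(100KR)$. The proof of Theorem \ref{thmcurve} is complete. \qed

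\section{Proofs of Corollaries \ref{corplane} and \ref{corsum}}
The map $(x,z)\mapsto(x,x^2+z)$ is a diffeomorphism of $\IR^2$, and Theorem \ref{thmcurve}(a) applies for each fixed $z$. So Corollary \ref{corplane} follows from the slicing lemma \cite[Corollary 7.12]{Fa}.

For Corollary \ref{corsum}, let $\psi_1,\psi_2\in\IQ(x)$ be such that $1,\psi_1,\psi_2$ are linearly independent over $\IQ$, and hence over $\IR$. The Wronskian of $\psi=(\psi_1,\psi_2)$ is then a non-zero rational function. By Proposition \ref{critical} and Lemma \ref{reduction}, the transcendental $\xi$ with $\psi(\xi)\notin\Mad(\lp)\cap\Mad^*(\lp)$ form a $\delta$-thin set for every $\delta$ below an absolute constant. The same is true of the union of these countably many sets and the set of real algebraic numbers. By Lemma \ref{thin}(b), the complement of this union has dimension $1$.

Let $\xi$ lie in this complement, and let $\alpha,\beta$ be as in the corollary. Then $(\alpha,\beta)=\psi(\xi)$ for one of our $\psi$. Hence $q\|q\alpha\|\|q\beta\|\geq\phi(q)$ for all $q\in\IN$, where $\phi=c/\lp$ for some $0<c\leq1/4$. Under this condition Widmer \cite[Corollary 1.2]{W} proved that
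$$\sum_{1\leq q\leq Q}\bigl(\|q\alpha\|\cdot\|q\beta\|\bigr)^{-1}\ll Q\Bigl(\log\frac{Q}{\phi(Q)}\Bigr)^2+\frac{Q}{\phi(Q)}\log\frac{Q}{\phi(Q)}.$$
The right-hand side is $\ll_cQ(\lp Q)^2$. Together with the lower bound from \cite{LV} this gives (\ref{LVsum}). \qed

\end{document}
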